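\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[The Weyl bound in the depth aspect]{The Weyl bound in the depth aspect for newforms on $\GL(2)$ with ramified central character}
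\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform whose level $N$ is a power of a fixed prime, and let $M$ be the conductor of its character. We prove that $L(\frac12+it,f)\ll (N^{1/6}+M^{1/3})N^\eps$. This is the Weyl bound whenever $M\le N^{1/2}$, and in particular for every newform that is supercuspidal at that prime. We obtain a bound of the same strength for the Rankin--Selberg convolution of $f$ with a fixed cusp form of level one. The first result is the non-archimedean counterpart of the uniform bound of Jutila and Motohashi. It extends the depth aspect bound of Hu, Petrow and Young, who treated the case $M=1$, $t=0$. The proof combines an exact formula in the local Kirillov model with an inequality between fourth moments that improves itself under iteration.
\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$. Let $f$ be a holomorphic or Maass newform of level $N=p^n$, and let $M$ be the conductor of its character. As $n\to\infty$, the convexity bound for the $L$-function of $f$ is $L(\frac12+it,f)\ll N^{1/4+\eps}$. The benchmark for improvements on it is the Weyl bound
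\begin{equation}\label{e:weyl}
L(\tfrac12+it,f)\ll N^{1/6+\eps}.
\end{equation}
In this introduction, implied constants may depend on $p$, $\eps$, $t$ and the weight or eigenvalue. The following results are known.

\begin{itemize}
\item The bound \eqref{e:weyl} holds if $M=1$ and $t=0$, by Hu, Petrow and Young \cite{HPY}. Their work builds on that of Conrey--Iwaniec \cite{CI} and Petrow--Young \cite{PY1,PY2}.
\item The bound \eqref{e:weyl} holds for the twists of one fixed form, by Blomer--Mili\'cevi\'c \cite{BM}; see also Munshi--Singh \cite{MS}.
\item For general $f$, Yang \cite{Y1} obtains the exponent $\frac14-\frac1{120}$. When $M=N^{1/2}$ his exponent is $\frac{11}{48}+\frac{\vartheta}{24}$, where $\vartheta=\frac7{64}$.
\end{itemize}

\begin{remark}
In the horizontal direction, Yang \cite{Y2} has recently proved \eqref{e:weyl} for $N=p^3$ and $p\to\infty$, when $f$ is simple supercuspidal at $p$. Such forms have $M\le N^{1/3}$.
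\end{remark}

The first result in the list comes from a cubic moment, and relies on the non-negativity of central values. As emphasized in \cite{Y2}, this method does not reach forms with non-trivial character. Yet the typical newform that is supercuspidal at $p$ has $M\asymp N^{1/2}$, and is not the twist of a fixed form. At the archimedean place, where $t$ plays the role of a ramified twist, the corresponding problem was solved in \cite{JM}.

\begin{theorem}[Jutila--Motohashi]
If $f$ is a Hecke--Maass cusp form of level one and spectral parameter $\kappa$, then $L(\frac12+it,f)\ll_\eps(\kappa+|t|)^{1/3+\eps}$, uniformly in $\kappa$ and $t$.
\end{theorem}

We prove the analogue of this theorem at the prime $p$. Our main result (Theorem~\ref{t:main}) applies to all cuspidal representations of $\GL_2(\A_\Q)$, with polynomial dependence on the data away from $p$. In classical language it reads as follows.

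\medskip
\textbf{Theorem A.} (cf.\ Theorem~\ref{t:main}) \emph{Let $f$, $M$, $N$ be as above, and let $g$ be a fixed cuspidal Hecke eigenform of level one. Then}
\begin{align*}
L(\tfrac12+it,f)&\ll (N^{1/6}+M^{1/3})N^\eps,\\
L(\tfrac12+it,f\times g)&\ll_g (N^{1/3}+M^{2/3})N^\eps.
\end{align*}
\emph{In particular, both $L$-functions satisfy the Weyl bound if $M\le N^{1/2}$.}
\medskip

The prime $p=2$ is allowed. The condition $M\le N^{1/2}$ holds for all supercuspidal and special local components, and for all principal series whose two characters have the same conductor. In the remaining case the conductor drops, as it does for $|t|$ close to $\kappa$ in the archimedean theorem. There Theorem A is subconvex for $M<N^{3/4-\delta}$, and we do not obtain \eqref{e:weyl}.

For $L(\frac12,f\times g)$ with arbitrary character, the exponent in \cite{Y1} is $\frac12-\frac1{60}$. Bounds of Weyl strength for Rankin--Selberg and triple product $L$-functions have been found in the spectral aspect \cite{JM2,BJN}, in a setting where both forms ramify \cite{Peng}, and, under the Ramanujan conjecture, at level $p^3$ \cite{MZ}.

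We deduce Theorem A from a fourth moment bound over a thin family containing $f$ (Theorem~\ref{t:moment}). One case of it is the estimate
\begin{equation}\label{e:fourth}
\sum_{f}|L(\tfrac12+it,f\otimes\chi)|^4\ll (N+q^{4/3})^{1+\eps},
\end{equation}
where $\chi$ has $p$-power conductor $q$, and $f$ runs over the newforms of level dividing $N$ with trivial character and bounded weight or eigenvalue. The families are defined by means of the following local result, which treats all types of representations at once.

\medskip
\textbf{Theorem B.} (cf.\ Theorem~\ref{t:local}) \emph{Let $\pi$ be a generic irreducible representation of $\GL_2(\Q_p)$ of conductor $N$, with central character of conductor $M$. Let $R$ be a power of $p$ that exceeds a sufficiently large constant multiple of $N^{1/3}+M^{2/3}$. Let $v$ be the characteristic function of $\Z_p^\times$ in the Kirillov model. Then there are $D,\tau\in\Q_p$ such that}
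\[
\Big(\pi\big(\mat10c1\big)v\Big)(y)=\psi\Big(\frac{Dc}{y+\tau c}\Big)v(y)\qquad\text{\emph{for all }}c\in R^2\Z_p .
\]
\medskip

To prove Theorem B we compute Whittaker values off the diagonal by Mellin inversion of the local functional equation. This is the ``basic identity'' of Saha \cite[Section 2]{Saha}.

Representations with the same $D$, $\tau$ and central character at $p$ are detected by a single Poincar\'e series. We estimate its norm by passing from Kloosterman sums to shifted convolution sums and expanding these spectrally. This outline goes back to Jutila \cite{Jut} and Sarnak \cite{Sar}, and is also that of \cite{JM,BJN}. We handle the shifted convolution sums in the Kirillov model, following Blomer--Harcos \cite{BH}, and we control their spectral coefficients by an $L^2$-norm, following Bernstein--Reznikov \cite{BR}. Roughly, the outcome is
\begin{equation}\label{e:rough}
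\frac1{R^2}\sum_{\pi}|L(\tfrac12,\pi)|^4\ll R^\eps+R^\eps\Big(\frac1{R^2}\sum_{\sigma}|L(\tfrac12,\sigma)L(\tfrac12,\sigma\otimes\bar\theta)|^2\Big)^{1/2}.
\end{equation}
Here $\sigma$ runs over forms of level dividing $R^2$ and trivial character, and $\theta$ has conductor $M$. A dual moment of this kind appears in \cite{MV,Y1}, and the lowering of the level from $R^3$ to $R^2$ was found for $R=p$ in \cite{Y2}.

If $M\le R$, the large sieve shows that the right side of \eqref{e:rough} is $O(R^{\eps})$. In the typical case $M\asymp R^{3/2}$ it does not. However, the twists $\sigma\otimes\bar\theta$ themselves form one of our families, for the same $R$. Each application of \eqref{e:rough} therefore halves the loss in the exponent, and we may start from the convexity bound. (Reciprocity formulas are also combined with H\"older's inequality in the work of Humphries--Khan \cite{HK}.)

\section{A formula in the local Kirillov model}\label{s:local}

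\subsection{Some notations}
In this section $|\cdot|$ is the $p$-adic absolute value. Thus $|q|=1/q$ if $q$ is a power of $p$. Let $\psi$ be a character of $\Q_p$ with kernel $\Z_p$, and put
\[
n(x)=\mat1x01,\qquad n^-(x)=\mat10x1,\qquad a(y)=\mat y001,\qquad w_c=\mat0{1/c}{-c}0 .
\]
Let $K_0(q)$ and $K_1(q)$ be the subgroups of $\GL_2(\Z_p)$ with bottom row congruent to $(0,*)$ and $(0,1)$ modulo $q$, respectively. We write $C(\cdot)$ for conductors, which are powers of $p$. A star on a sum restricts it to invertible residues. \emph{Throughout the paper, implied constants may depend on $p$.}

Let $\pi$ be a generic irreducible representation of $\GL_2(\Q_p)$ with central character $\omega$. We realize it in its Kirillov model, where $(n(x)a(t)u)(y)=\psi(xy)u(ty)$. Let $v$ be the characteristic function of $\Z_p^\times$, and put
\[
Q(\pi)=\max\big(C(\pi)^{1/2},C(\omega)\big).
\]
We need two consequences of the classification of representations and of \cite[Proposition 3.4]{Tun}; for the second, see also \cite[Section 2]{Saha}.
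\begin{itemize}
\item[(F1)] $C(\pi\otimes\eta)\le\max(Q(\pi),C(\eta))^2$ for each character $\eta$. If $C(\eta)>Q(\pi)$, then equality holds, and $\pi\otimes\eta$ and its dual have trivial $L$-factor.
\item[(F2)] If $\pi$ is unitary and $C(\omega)^2>C(\pi)$, then $\pi=\chi_1\boxplus\chi_2$ with $\chi_1,\chi_2$ unitary, $C(\chi_1)=C(\omega)$ and $C(\chi_2)=C(\pi)/C(\omega)$.
\end{itemize}

\subsection{The main result}
From now on, $R\ge p^{20}$ is a power of $p$.

\begin{definition}
We say that $\pi$ has \emph{scale $R$} if $\pi=\pi_0\otimes\chi$, where $\pi_0$ has central character $\omega_0$ and
\[
C(\pi_0)\le p^{-10}R^3,\qquad C(\omega_0)\le p^2,\qquad C(\chi)\le p^{-5}R^{3/2}.
\]
We then fix $\tau$ such that $\chi(\exp x)=\psi(\tau x)$ for $x\in p^2\Z_p$.
\end{definition}

In this situation $|\tau|$, $Q(\pi_0)$ and $Q(\pi)$ are at most $p^{-5}R^{3/2}$.

\begin{remark}\label{r:scale}
Every $\pi$ has scale $R$ for some $R\ll Q(\pi)^{2/3}$. Indeed, we may choose $\chi$ with $\chi^2=\omega$ on $1+p^2\Z_p$ and $C(\chi)\ll C(\omega)$, and apply (F1) to $\pi_0=\pi\otimes\chi^{-1}$.
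\end{remark}

\begin{theorem}\label{t:local}
Let $\pi=\pi_0\otimes\chi$ have scale $R$. There is $D\in\Q_p$ with $|D|\le p^{-10}R^3$ such that
\begin{equation}\label{e:local}
(n^-(c)v)(y)=\psi\Big(\frac{Dc}{y+\tau c}\Big)v(y)\qquad(c\in R^2\Z_p).
\end{equation}
We have $C(\pi)\le\max(|D|,R^2)$. If $C(\pi_0)\le R^2$, we may take $D=-\tau^2$.
\end{theorem}

The proof occupies the next four subsections. Unramified twists do not affect the statement, so we assume that $\chi(p)=\omega_0(p)=1$. We extend characters of $\Z_p^\times$ to $\Q_p^\times$ by letting them be trivial at $p$.

\subsection{The untwisted case}

\begin{lemma}\label{l:untwisted}
There is $D_0$ with $|D_0|\le C(\pi_0)$ such that, in $\pi_0$, we have $(n^-(c)v)(y)=\psi(D_0c/y)v(y)$ for $c\in R^2\Z_p$. If $C(\pi_0)\le R^2$, we may take $D_0=0$.
\end{lemma}
\begin{proof}
Consider the groups
\[
I=\begin{bmatrix}1+R\Z_p&R^{-1}\Z_p\\R^2\Z_p&1+R\Z_p\end{bmatrix},\qquad
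I'=\begin{bmatrix}1+R\Z_p&\Z_p\\R^3\Z_p&1+R\Z_p\end{bmatrix}.
\]
The group $I'$ is normal in $I$, with abelian quotient. The newvector of $\pi_0$ is fixed by $I'$, and its Kirillov function does not vanish at $1$. Averaging its translates by $n(b)$ against $\psi(-b)$, for $b\in R^{-1}\Z_p$, we obtain a non-zero multiple of the characteristic function $u$ of $1+R\Z_p$.

Any $I'$-fixed vector on which these $n(b)$ act by $\psi(b)$ is supported on $1+R\Z_p$ and constant there. Hence $n^-(c)u=\psi(D_0c)u$ for some $D_0$ and all $c\in R^2\Z_p$. This character is trivial whenever $n^-(c)$ fixes the newvector, which gives the assertions on $D_0$. Finally, $v$ is a sum of translates $a(y^{-1})u$, and $n^-(c)a(y^{-1})=a(y^{-1})n^-(c/y)$.
\end{proof}

\subsection{Some facts on Gauss sums}
Let $q\ge R^2$ be a power of $p$ and let $\mu$ have conductor $q$. Write $\mu(\exp x)=\psi(\alpha x)$ for $x\in p^2\Z_p$, so that $|\alpha|=q$. Put
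\[
y_\mu=-q\alpha\in\Z_p^\times,\qquad G(\mu)=\sumstar_{y\bmod q}\mu(y)\psi(y/q).
\]
We may take $y_{\mu\chi^{\pm1}}=y_\mu\mp q\tau$ and $y_{\mu\omega_0}=y_\mu$. The first part of the next lemma is the usual stationary phase principle.

\begin{lemma}\label{l:gauss}
\begin{enumerate}
\item If $\Phi$ is a function on $\Z_p^\times$ that is periodic modulo $R/p$, then $\sum^*_{y\bmod q}\mu(y)\psi(y/q)\Phi(y)=\Phi(y_\mu)G(\mu)$.
\item $G(\mu\chi)G(\mu\chi^{-1})=G(\mu)^2\,\psi(-\tau^2q/y_\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q_1$ be a power of $p$ with $q_1^2\le q/p^2$. For $x\in\Z_p$ we have $\mu(1+qx/q_1)=\psi(-y_\mu x/q_1)$. Replacing $y$ by $y(1+qx/q_1)$ and averaging over $x$ therefore restricts the sum to $y\equiv y_\mu\pmod{q_1}$. The choice $q_1=R/p$ proves (1).

Now take $q_1$ as large as possible and write $y=y_\mu\exp x$. Then
\[
G(\mu)=\mu(y_\mu)\psi(-\alpha)\sum_{x\in q_1\Z/q\Z}\psi\big(-\alpha(\exp x-1-x)\big).
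\]
The arguments of $\psi$ in this sum have absolute value at most $p^4$. Passing to $\mu\chi^{\pm1}$ multiplies $\alpha$ and $y_\mu$ by $1\pm z$, where $z=\tau/\alpha\in p^4\Z_p$, and so leaves the sum unchanged. Therefore
\[
\frac{G(\mu\chi)G(\mu\chi^{-1})}{G(\mu)^2}=\mu(1-z^2)\chi\Big(\frac{1+z}{1-z}\Big)
=\psi\Big(\alpha\sum_{j\ge1}\frac{z^{2j}}{j(2j-1)}\Big).
\]
Since $|\alpha z^4|=|\tau|^4q^{-3}\le p^{-20}$, only the term $\alpha z^2=-\tau^2q/y_\mu$ matters.
\end{proof}

\subsection{The local functional equation}
Let $\eta$ be a character of $\Z_p^\times$. The functional equation of Jacquet and Langlands \cite{JL} states that
\[
\int (w_1u)(y)(\omega\eta)^{-1}(y)|y|^{\frac12-s}\,d^\times y=\gamma(s,\pi\otimes\eta)\int u(y)\eta(y)|y|^{s-\frac12}\,d^\times y .
\]
Take $u=\eta^{-1}v$. As $L$-factors have degree at most two, we see that
\begin{equation}\label{e:support}
w_1(\eta^{-1}v)\text{ is supported on }|y|\le p^2C(\pi\otimes\eta).
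\end{equation}
If $q=C(\eta)>Q(\pi)$, then (F1) gives the exact formula
\begin{equation}\label{e:weylelement}
\big(w_1(\eta^{-1}v)\big)(y/q^2)=\eps(\tfrac12,\pi\otimes\eta)\,\omega\eta(y)\,v(y).
\end{equation}

\begin{lemma}\label{l:basic}
Let $q\ge R^2$ be a power of $p$, and put $\Phi=n^-(q)v$. Then $\Phi(y)\psi(-y/q)$ is supported on $\Z_p^\times$, where it is a combination of characters of conductor $q$. If $C(\eta)=q$, then
\begin{equation}\label{e:basic}
\sumstar_{y\bmod q}\Phi(y)\psi(-y/q)\overline{\omega\eta}(y)=\omega(-1)G(\eta)\eps(\tfrac12,\pi\otimes\eta).
\end{equation}
\end{lemma}
\begin{proof}
We have $n^-(q)=-q\cdot n(1/q)a(q^{-2})w_1n(1/q)$ and
\[
n(1/q)v=\varphi(q)^{-1}\sum_{C(\eta)=q}G(\eta)\eta^{-1}v .
\]
Now apply \eqref{e:weylelement}.
\end{proof}

\subsection{The proof of Theorem~\ref{t:local}}
Since $v$ is fixed by $a(\Z_p^\times)$, it suffices to prove \eqref{e:local} for $c=q$. Let $C(\eta)=q$ and $\mu=\chi\eta$, so that $\pi\otimes\eta=\pi_0\otimes\mu$. Apply \eqref{e:basic} to $\pi_0$ and $\mu$, and evaluate the left side by Lemmas~\ref{l:untwisted} and \ref{l:gauss}(1). This gives
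\[
\overline{G(\omega_0\mu)}\,\psi(D_0q/y_\mu)=\omega(-1)G(\mu)\eps(\tfrac12,\pi\otimes\eta).
\]
We have $\omega\eta=\omega_0\mu\chi$, and $y_{\mu\chi}\equiv y_\mu\pmod{p^2}$. So Lemma~\ref{l:gauss}(1) also gives $\overline{G(\omega_0\mu)}/\overline{G(\omega\eta)}=G(\mu\chi)/G(\mu)$. The right side of \eqref{e:basic} for $\pi$ is thus
\[
\overline{G(\omega\eta)}\,\frac{G(\mu\chi^{-1})G(\mu\chi)}{G(\mu)^2}\,\psi\Big(\frac{D_0q}{y_\mu}\Big)
=\overline{G(\omega\eta)}\,\psi\Big(\frac{Dq}{y_{\omega\eta}+\tau q}\Big),
\]
where $D=D_0-\tau^2$. The function $\psi(Dq/(y+\tau q))$ is periodic modulo $R/p$. Its product with $\psi(-y/q)$ therefore involves only characters of conductor $q$, and by Lemma~\ref{l:gauss}(1) it satisfies \eqref{e:basic}. This proves \eqref{e:local}.

It follows that $v$ is fixed by $K_1(\max(|D|,R^2))$, which bounds $C(\pi)$. The remaining assertions come from Lemma~\ref{l:untwisted}. \qed

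\subsection{A Kloosterman sum}
We record one more consequence of the functional equation.

\begin{lemma}\label{l:bessel}
Let $\pi$ have scale $R$, let $|c|^{-1}=q\ge R^2$, and let $m,n\in\Z_p^\times$. If $u$ is supported on $\Z_p^\times$ and periodic modulo $R$, then
\[
\sumstar_{a\bmod q}\psi(an/c)\big(w_cn(-a/c)u\big)(m)=u(n)\sumstar_{a\bmod q}\psi(an/c)\big(w_cn(-a/c)v\big)(m).
\]
\end{lemma}
\begin{proof}
If $p\mid a$, then $n(-a/c)u$ is a combination of vectors $\eta^{-1}v$ with $C(\eta)<q$. By (F1), \eqref{e:support} and \eqref{e:weylelement}, the vectors $w_1(\eta^{-1}v)$ vanish at $m/c^2$. As $w_c=c\cdot a(c^{-2})w_1$, we may drop the stars. The complete sum over $a$ replaces $u$ by $q$ times its restriction to $n+q\Z_p$, where it equals $u(n)v$.
\end{proof}

\section{Bounds for shifted products}\label{s:products}

\subsection{Some notations}
From now on $|\cdot|$ is the real absolute value, and $|\cdot|_p$ the $p$-adic one. Let $\psi$ be the $p$-component of the character of $\Q\bs\A$ that equals $e(x)=e^{2\pi ix}$ on $\R$. Automorphic representations are unitary. We write $Z_\pi$ for the analytic conductor of $\pi$ divided by $C(\pi_p)$. We write $\lambda_\pi(n)$ for the Dirichlet coefficients of $L(s,\pi)$, and put $\lambda_\pi(-n)=\lambda_\pi(n)$.

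Let $\phi$ be a vector in a generic $\pi$ that is new at all primes other than $p$. Its remaining components are described by a Kirillov function $W$ on $\Q_p^\times\times\R^\times$. For $h=p^\kappa h'$ with $h'\in\Z$ prime to $p$, the $h$-th Fourier coefficient of $\phi$ at the real matrix $a(y)$ is
\begin{equation}\label{e:coefficient}
\lambda_\pi(h')|h'|^{-1/2}W(h,hy).
\end{equation}
If $\pi$ is cuspidal, Rankin--Selberg theory \cite[Lemma 2.2.3]{MV} and the bounds of \cite{Iw,HL} for $L(1,\pi,{\rm Ad})$ give
\begin{equation}\label{e:norm}
(C(\pi_p)Z_\pi)^{-\eps}\|W\|_2\ll_\eps\|\phi\|\ll_\eps(C(\pi_p)Z_\pi)^{\eps}\|W\|_2 .
\end{equation}
The same holds for the Eisenstein representations $\mu\boxplus\mu^{-1}$ with $\mu^2$ ramified, with the norm that occurs in the spectral decomposition.

Let $\rho$ be either a fixed cuspidal representation of $\PGL_2(\A)$ of level one, or $1\boxplus1$. In the latter case $\lambda_\rho$ is the divisor function, and $L(s,\pi\times\rho)=L(s,\pi)^2$. Implied constants may depend on $\rho$. For $U$ in the Kirillov model of $\rho_\infty$, let $E_U\in\rho$ be the form with Kirillov function $v\otimes U$. It is obtained from a form spherical at $p$ by subtracting its average over $n(p^{-1}\Z_p)$. Hence it is fixed by $K_0(p^2)$, and its constant term vanishes at $g$ whenever $g_p$ is upper triangular.

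Let $r\ge p^{20}$ be a power of $p$, let $B$ be the largest power of $p$ with $B^2\le r$, and put $\xi=1/(2r)\in\Q_p$. We study the function
\begin{equation}\label{e:product}
\Psi(g)=E_{U_1}(g\,n(\xi))\,\overline{E_{U_2}(g\,n(-\xi))}
\end{equation}
on $\PGL_2(\Q)\bs\PGL_2(\A)$. For a character $\nu$ of $\Z_p^\times$ of conductor $r$, we define
\[
\Psi_\nu(g)=\avg_{t\in\Z_p^\times}\ \avg_{|b|_p\le B}\ \bar\nu(t)\,\Psi(g\,n(b)a(t)).
\]

\subsection{The $L^2$-norm}

\begin{lemma}\label{l:norm}
The function $\Psi$ is rapidly decreasing, and $\|\Psi\|\ll_\eps r^\eps\mathcal S(U_1)\mathcal S(U_2)$ for a fixed Sobolev norm $\mathcal S$.
\end{lemma}
\begin{proof}
This is clear for cuspidal $\rho$, so let $\rho=1\boxplus1$. We suppress the Sobolev norms. By $K_0(p^2)$-invariance, the constant term of $E_U$ at a cusp $x\in\mathbb P^1(\Q)$ vanishes at $g$ unless $|g_p^{-1}x|_p\le p$. The balls $\pm\xi+p^{-1}\Z_p$ are disjoint. So for any $g$ and $x$, at least one factor of $\Psi$ has no constant term at $x$.

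Let $H_\pm$ be the height of $gn(\pm\xi)$ on the modular surface, attained at the cusp $x_\pm$. The corresponding factor of $\Psi$ is $O(H_\pm^{1/2+\eps})$, and it decays rapidly in $H_\pm$ if it has no constant term at $x_\pm$. At any given cusp, the heights of the two points differ by a factor of at most $r^2$. In particular $x_+=x_-$ once $\max H_\pm>r^2$. This proves the rapid decay. It also shows that the set where $x_+=x_-$ contributes
\[
\ll1+\int_1^{r^4}y^{1+2\eps}\,\frac{dy}{y^2}\ll r^{8\eps}
\]
to $\|\Psi\|^2$.

By a dyadic decomposition, it remains to show that the set where $x_+\neq x_-$, $H_+\ge Y_1$ and $H_-\ge Y_2$ has measure $O(1/Y_1Y_2)$. The two points correspond to a unimodular lattice $\Lambda$ and a sublattice $\Lambda'$ with $\Lambda/\Lambda'\simeq\Z/r^2\Z$. Given $\Lambda$, all such $\Lambda'$ are equally likely. The condition $H_+\ge Y_1$ has measure $O(1/Y_1)$. The other conditions require $\Lambda'$ to contain a vector of length at most $rY_2^{-1/2}$ that is not parallel to the shortest vector of $\Lambda$. There are $O(r^2p^{-2j}/Y_2)$ such vectors in $p^j\Lambda\setminus p^{j+1}\Lambda$, and each lies in $\Lambda'$ with probability at most $p^j/r^2$. Summing over $j\ge0$ gives $O(1/Y_2)$.
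\end{proof}

\subsection{Lowering the level}

\begin{lemma}\label{l:level}
The function $\Psi_\nu$ transforms by $\nu$ under $a(\Z_p^\times)$. It is fixed by $n(b)$ for $|b|_p\le B$, and by $n^-(c)$ for $|c|_p\le B/(pr)^2$.
\end{lemma}
\begin{proof}
Only the last claim needs proof. The function $\Psi_\nu(g)$ is the average of
\[
\bar\nu(r(x_1-x_2))\,E_{U_1}(gn(x_1))\,\overline{E_{U_2}(gn(x_2))}
\]
over the set where $|x_1-x_2|_p=r$ and $|(x_1+x_2)/2|_p\le B$. There $|x_i|_p\le pr$, and $n^-(c)n(x_i)\in n(x_i')K_0(p^2)$ with $x_i'=x_i/(1+cx_i)$. Put $\Pi=(1+cx_1)(1+cx_2)$. Then
\[
x_1'-x_2'=\frac{x_1-x_2}{\Pi},\qquad \frac{x_1'+x_2'}2=\frac{(x_1+x_2)/2+cx_1x_2}{\Pi}.
\]
We have $|cx_1x_2|_p\le B$ and $|\Pi-1|_p\le B^2/r^2\le1/r$. So the substitution preserves the set, its measure, and the value of $\nu$.
\end{proof}

\begin{lemma}\label{l:saving}
We have $\sum_{C(\nu)=r}\|\Psi_\nu\|^2\ll r^{-1/2}\|\Psi\|^2$.
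\end{lemma}
\begin{proof}
The $\Psi_\nu$ are mutually orthogonal, and their sum $\Psi^\flat$ is an orthogonal projection of $\Psi$. Translate all these functions by $a(\xi)^{-1}$, keeping their names. Then $\Psi$ is fixed by $t_\beta=\mat1\beta\beta1$ for $\beta\in p\Z_p$, since
\[
n(\mp\xi)a(\xi)t_\beta a(\xi)^{-1}n(\pm\xi)=\mat{1\mp\beta}0{\beta/\xi}{1\pm\beta}\in K_0(p^2).
\]

Put $r_1=p^2r/B\asymp r^{1/2}$. By Lemma~\ref{l:level} and the Iwahori decomposition, the group $1+r_1M_2(\Z_p)$ acts on $\Psi_\nu$ by a character $1+X\mapsto\psi(\alpha(X_{11}-X_{22}))$ with $|\alpha|_p=r$. So for $x\in r_1\Z_p$, the matrix $n(x)$ fixes $\Psi^\flat$ and multiplies $t_\beta\Psi_\nu$ by $\psi(2\alpha\beta x/(1-\beta^2))$. Hence $t_\beta\Psi^\flat$ is orthogonal to $\Psi^\flat$ if $|2\beta|_p>r_1/r$. Up to a scalar, $t_\beta^{-1}t_{\beta'}=t_{(\beta'-\beta)/(1-\beta\beta')}$. We therefore obtain $\gg r^{1/2}$ mutually orthogonal translates of $\Psi^\flat$. Each has inner product $\|\Psi^\flat\|^2$ with $\Psi$, and Bessel's inequality completes the proof.
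\end{proof}

\subsection{The spectral components}

\begin{lemma}\label{l:spectral}
Let $\sigma$ be a cuspidal or unitary Eisenstein representation of $\PGL_2(\A)$. Let $\phi\in\sigma$ be a non-zero vector that is spherical at the primes other than $p$ and has the properties listed in Lemma~\ref{l:level}.
\begin{enumerate}
\item $\sigma_p=\mu\boxplus\mu^{-1}$ with $C(\mu\nu^{-1})\le p^4$. In particular $C(\sigma_p)=r^2$, and a given $\sigma$ arises for $O(1)$ characters $\nu$.
\item For $p^\kappa\ge B$ and $t\in\Z_p^\times$, the Kirillov function of $\phi$ satisfies $W(p^\kappa t,y)=\nu(t)W_\kappa(y)$, where
\[
\|W_\kappa\|_2\ll_\eps (rZ_\sigma)^\eps\,r^{1/4}p^{-\kappa/2}\,\|\phi\| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\sigma'=\sigma_p\otimes\nu^{-1}$. Viewed in $\sigma'$, the $p$-adic translate $a(B)\phi$ is fixed by $K_1(p^3r)$. The central character $\nu^{-2}$ of $\sigma'$ has conductor at least $r/p$. So (F2) applies, and proves (1).

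By newform theory \cite{Cas}, the $K_1(p^3r)$-fixed vectors of $\sigma'$ are combinations of the translates of the newvector by $a(p^{-i})$, $0\le i\le4$. By (F2), either $L(s,\sigma')=1$ or $L(s,\sigma')=(1-zp^{-s})^{-1}$ with $|z|=1$. So the values of the newvector at $p^j$, $j\ge0$, either vanish for $j>0$ or equal $z^jp^{-j/2}$. It follows that $\|W_\kappa\|_2\ll(B/p^\kappa)^{1/2}\|W\|_2$. Now use \eqref{e:norm}.
\end{proof}

\section{The global application}

\subsection{The main results}

\begin{theorem}\label{t:main}
For each $\eps>0$ there is $A>0$ such that every cuspidal automorphic representation $\pi$ of $\GL_2(\A)$ satisfies
\[
L(\tfrac12,\pi\times\rho)\ll_\eps Q(\pi_p)^{2/3+\eps}Z_\pi^A .
\]
In particular, $L(\frac12,\pi)\ll_\eps Q(\pi_p)^{1/3+\eps}Z_\pi^A$.
\end{theorem}

Theorem A follows on twisting by powers of the idelic norm.

\begin{definition}
Let $Z\ge2$. An \emph{$(R,Z)$-family} is a set $\mathcal F$ of cuspidal representations $\pi$, with central characters trivial on $\R_{>0}$, such that the following hold.
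\begin{enumerate}
\item All $\pi\in\mathcal F$ have $Z_\pi\le Z$, and have the same prime-to-$p$ conductor $N_0$.
\item All $\pi_p$ have scale $R$ with the same $\tau$, and satisfy Theorem~\ref{t:local} with the same $D$.
\item The central characters of the $\pi_p$ have the same restriction $\omega$ to $\Z_p^\times$.
\end{enumerate}
We put $\mathcal M_\rho(\mathcal F)=\sup_{|u|\le Z}\sum_{\pi\in\mathcal F}|L(\frac12+iu,\pi\times\rho)|^2$.
\end{definition}

\begin{theorem}\label{t:moment}
For each $\eps>0$ there is $A>0$ such that $\mathcal M_\rho(\mathcal F)\ll_\eps R^{2+\eps}Z^A$ for all $(R,Z)$-families $\mathcal F$.
\end{theorem}

By Remark~\ref{r:scale}, Theorem~\ref{t:main} is the case of a family with one member.

\begin{remark}\label{r:twists}
Let $\theta$ be a Dirichlet character whose conductor has $p$-part at most $p^{-5}R^{3/2}$ and prime-to-$p$ part at most $Z$. Let $\sigma$ run over the cuspidal representations of $\PGL_2(\A)$ of conductor dividing $R^2$ with $Z_\sigma\le Y$. By the last assertion of Theorem~\ref{t:local}, the twists $\sigma\otimes\theta$ form an $(R,O(YZ^2))$-family. So Theorem~\ref{t:moment} contains \eqref{e:fourth}.
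\end{remark}

Fix a small $\eps>0$ and put $T=p^{50}(R^\eps Z)^{10}$. We write $x\lle y$ if $x\ll_\eps T^{O(1)}y$, \emph{where the exponent does not depend on $\eps$}. It may depend on the constant $A$ below and on the order of any derivatives taken. Put
\[
\mathcal I(\sigma,\theta)=\iint_{\R^2}\frac{|L(\frac12+iu_1,\sigma)L(\frac12+iu_2,\sigma\otimes\bar\theta)|}{(1+|u_1|+|u_2|)^{A}}\,du_1\,du_2 .
\]

\begin{proposition}\label{p:key}
Let $A$ be sufficiently large and let $\mathcal F$ be an $(R,Z)$-family. Then
\[
\mathcal M_\rho(\mathcal F)\lle R^2+R\max_\theta\Big(\sum_\sigma Z_\sigma^{-A}\,\mathcal I(\sigma,\theta)^2\Big)^{1/2}.
\]
Here $\theta$ is as in Remark~\ref{r:twists}, and $\sigma$ runs over the cuspidal representations of $\PGL_2(\A)$ of conductor dividing $R^2$.
\end{proposition}

We prove this in the next four subsections.

\subsection{A Poincar\'e series}
The series $L(s,\pi\times\rho)$ is the product of $\sum_{p\nmid n}\lambda_\pi(n)\lambda_\rho(n)n^{-s}$, an Euler factor at $p$ that converges absolutely for $\Re s=\frac12$, and a Dirichlet $L$-function at $2s$. Its analytic conductor at $\frac12+iu$ is $O(C(\pi_p)^2Z^6)$. We apply the approximate functional equation \cite[Theorem 5.3]{IK}, a dyadic partition and Mellin inversion. It then suffices to bound $\sum_{\pi\in\mathcal F}|\mathcal L_\pi|^2$, where
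\[
\mathcal L_\pi=X^{1/2}\sum_{p\nmid n}\frac{\lambda_\pi(n)\lambda_\rho(n)}{n}\,\overline{V(n/X)} .
\]
Here $V$ is smooth, supported in $[1,4]$, independent of $\pi$, and satisfies $V^{(j)}\lle1$. By the conductor bound in Theorem~\ref{t:local}, we may assume that
\begin{equation}\label{e:length}
1\ll X\le\max(|D|_p,R^2)\,T^{1/2}.
\end{equation}

We work on $\SL_2(\R)$, identifying $a(y)$ with $y^{-1/2}a(y)$ for $y>0$. Let $\Gamma=\Gamma_1(N_0)\cap\Gamma_0(R^2)$, $\Gamma'=\Gamma\cap\Gamma(R^3)$ and $\Gamma_\infty=n(\Z)$. For $\gamma=\mat abcd\in\Gamma$ we have $\gamma^{-1}=n(-b/a)\mat{1/a}00an^-(-c/a)$. So \eqref{e:local} gives
\begin{equation}\label{e:phigamma}
\Phi_\gamma(y):=(\pi_p(\gamma^{-1})v)(y)=\omega(a)\,\psi\Big(\frac{-Dac}{y-\tau ac}\Big)v(y).
\end{equation}
This function is the same for all $\pi\in\mathcal F$. It is periodic modulo $R$, and it depends only on $\Gamma'\gamma\Gamma_\infty$. Put
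\[
S_\gamma(x)=\sum_{p\nmid n}\lambda_\rho(n)n^{-1/2}V(n/X)\Phi_\gamma(n)e(nx).
\]

Let $\beta_0\in C_c^\infty(-1,1)$ be real, with integral $1$ and vanishing moments of orders $1,\dots,J$, where $J$ is large in terms of $\eps$. Define
\[
\beta(a(Y)n^-(u))=Y^2T^2\beta_0(T(Y-1))\beta_0(Tu).
\]
Let $f_\gamma(n(x)a(1/X)s)=S_\gamma(x)\beta(s)$ for $s=a(Y)n^-(u)$, and let $f_\gamma=0$ elsewhere. In these coordinates Haar measure is $XY^{-2}dx\,dY\,du$. The Poincar\'e series
\[
P(g)=\sum_{\gamma\in\Gamma/\Gamma_\infty}f_\gamma(\gamma^{-1}g)
\]
is $\Gamma'$-invariant. We use the inner product $[\Gamma:\Gamma']^{-1}\int_{\Gamma'\bs\SL_2(\R)}$.

\begin{lemma}\label{l:poincare}
We have $\sum_{\pi\in\mathcal F}|\mathcal L_\pi|^2\lle 1+R^2X^{-1}\|P\|^2$.
\end{lemma}
\begin{proof}
Fix $U_0\in C_c^\infty(\R_{>0})$ equal to $1$ on $[1,4]$. Let $F_\pi\in\pi$ have Kirillov function $v\otimes U_0$. These forms are fixed by $a(\widehat\Z^\times)$, so their adelic inner products can be computed on $\Gamma'\bs\SL_2(\R)$. Thus they are orthogonal, and $\|F_\pi\|^2\lle R^2$ by \eqref{e:norm}.

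The $n$-th Fourier coefficient of $F_\pi(\gamma g)$ is $\Phi_\gamma(n)$ times that of $F_\pi(g)$. Unfolding gives
\[
\langle F_\pi,P\rangle=X\sum_{p\nmid n}\frac{\lambda_\pi(n)\lambda_\rho(n)}n\,\overline{V(n/X)}\int\beta(s)\,(\pi_\infty(s)U_0)(n/X)\,\frac{dY\,du}{Y^2}.
\]
The Lie algebra acts on the Kirillov model by differential operators whose coefficients are $O(Z)$ on the support of $U_0$. So the Sobolev norm of $U_0$ of order $j$ is $O_j(Z^j)$. By Taylor's theorem the integral is $1+O(Z^{O(1)}(Z/T)^J)$. Hence $\langle F_\pi,P\rangle=X^{1/2}\mathcal L_\pi$, up to an error smaller than any prescribed power of $(RZ)^{-1}$. Since $|\mathcal F|\ll(RZ)^{O(1)}$, the result follows from Bessel's inequality.
\end{proof}

\subsection{The norm of the Poincar\'e series}
Unfolding once, we get
\[
\|P\|^2=\int_{\Gamma_\infty\bs\SL_2(\R)}\ \avg_{\gamma_0\in\Gamma'\bs\Gamma}f_{\gamma_0}(g)\sum_{\gamma\in\Gamma/\Gamma_\infty}\overline{f_{\gamma_0\gamma}(\gamma^{-1}g)}\,dg .
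\]
The terms with $c=0$ contribute $\lle X$. Write $X\mathcal O$ for the remaining terms, in which $N_0R^2\mid c$. There we restrict $a$ to residues modulo $c$ and extend the integral to $\SL_2(\R)$.

We have $\gamma^{-1}=n(-d/c)w_cn(-a/c)$. Put $z=c/X$ and write
\begin{equation}\label{e:g2}
\gamma^{-1}g=n\Big(\frac{t-d}c\Big)a(1/X)s_2,\qquad s_2=a(Y)n^-(u).
\end{equation}
Multiplying out, we find that $f_{\gamma_0}(g)=0$ unless $t>0$, and that then
\begin{equation}\label{e:g1}
g=n\Big(\frac{a-1/t}{c}\Big)a(1/X)s_1,\qquad s_1=a(Y/t^2)n^-(u+Yz/t).
\end{equation}
Put
\[
s=s_2s_1^{-1},\qquad d\varpi_z=\beta(s_1)\beta(s_2)Y^{-2}\,dt\,dY\,du .
\]
On the support of $d\varpi_z$ we have $t,Y=1+O(1/T)$, $|u|\le1/T$ and $|z|\le4/T$. The density of $d\varpi_z$ and the matrix $s$ are smooth in $(t,Y,u,z)$, with derivatives $\lle1$.

Write $c=qc_0$, with $q\ge R^2$ a power of $p$ and $p\nmid c_0$. Since $q\le4X/T$, the bound \eqref{e:length} forces $|D|_p>R^2$. So $r=|D|_p/q$ satisfies
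\begin{equation}\label{e:r}
p^{20}\le r\le p^{-10}R,\qquad X/q\le rT^{1/2}.
\end{equation}

We now remove the average over $\gamma_0$. Apply Lemma~\ref{l:bessel} to $\Phi_{\gamma_0}$. With the Chinese remainder theorem, it gives
\[
\sum_a\Phi_{\gamma_0\gamma}(m)\,e\Big(-\frac{an+dm}c\Big)=\Phi_{\gamma_0}(n)\sum_a\Phi_\gamma(m)\,e\Big(-\frac{an+dm}c\Big)
\]
for $p\nmid mn$. As $|\Phi_{\gamma_0}(n)|=1$, every $\gamma_0$ contributes the same as $\gamma_0=1$.

Next, $S_1(x)=E_V(n(x)a(1/X))$, and $E_V$ is $\Gamma$-invariant. So \eqref{e:g2} and \eqref{e:g1} give the following form of Voronoi's formula:
\[
S_1\Big(\frac{a-1/t}c\Big)=E_V(\gamma^{-1}gs_1^{-1})=\sum_{p\nmid n}b_s(n)\,e\Big(\frac{n(t-d)}c\Big).
\]
Here $b_s(n)=\lambda_\rho(n)|n|^{-1/2}(\rho_\infty(s)V)(n/X)$, and $n$ takes both signs. Inserting \eqref{e:phigamma} and writing $h=n-m$, we arrive at
\begin{equation}\label{e:off}
\mathcal O=\sum_c\frac1{|c|}\int\sum_{p\nmid mn}b_s(n)\overline{b_1(m)}\,e\Big(\frac{ht}c\Big)\mathcal K(m,n;c)\,d\varpi_{c/X},
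\end{equation}
where
\[
\mathcal K(m,n;c)=\sumstar_{\substack{d\bmod c\\ d\equiv1\bmod N_0}}\omega(d)\,e\Big(-\frac{hd}c\Big)\psi\Big(\frac{Dc}{md-\tau c}\Big).
\]

\subsection{The character sum}

\begin{lemma}\label{l:symmetric}
The sum $\mathcal K(m,n;c)$ vanishes unless $|h|_p\le R^{-1/2}$. In that case it is unchanged when $md-\tau c$ is replaced by $(m+n)d/2$.
\end{lemma}
\begin{proof}
Multiply the $p$-component of $d$ by $1+Rx$ and average over $x\in\Z_p$. The last factor in the sum is unaffected, and $\omega(1+Rx)=\psi(2\tau Rx)$. So only those $d$ with $|hd/c+2\tau|_p\le R$ contribute. This forces $|h|_p\le R^{3/2}/q\le R^{-1/2}$.

For such $h$ the number $(m+n)/2$ is a $p$-adic unit, and the modified sum is restricted to the same $d$. For these $d$,
\[
|md-\tau c-(m+n)d/2|_p=|(hd+2\tau c)/2|_p\le pR/q\le p/R .
\]
As $|Dc|_p=r\le p^{-10}R$, the two sums agree.
\end{proof}

On $\Z_p^\times$, the function $y\mapsto\psi(Dq/y)$ is a combination of the characters $\nu$ of conductor $r$, with coefficients of modulus $r^{1/2}/\varphi(r)$. We use this at $y=(m+n)d/(2c_0)$.

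On the other hand, let $\Psi_s$ be the function \eqref{e:product} with $U_1=\rho_\infty(s)V$ and $U_2=V$. For $|h|_p\le R^{-1/2}\le 1/B$, the $h$-th Fourier coefficient of $\Psi_{s,\nu}$ at $a(1/X)$ is
\[
\widehat\Psi_{s,\nu}(h)=\sum_{n-m=h}b_s(n)\overline{b_1(m)}\ \avg_{y\in\Z_p^\times}\bar\nu(y)\,\psi\Big(\frac{y(m+n)}{2r}\Big).
\]
The average is $\nu((m+n)/2)$ times a constant of the same modulus $r^{1/2}/\varphi(r)$.

Detect the condition $d\equiv1\pmod{N_0}$ by characters $\theta_0$ modulo $N_0$, and let $\theta$ be the primitive Dirichlet character inducing $d\mapsto\omega(d)\theta_0(d)$. It is as in Remark~\ref{r:twists}. Then \eqref{e:off} gives
\begin{equation}\label{e:offsplit}
|\mathcal O|\le\sum_q\max_\theta\sum_{C(\nu)=r}|\mathcal O_\nu|,
\end{equation}
where, with $\mathcal G(h;c)=\sum^*_{d\bmod c}\theta\nu(d)e(-hd/c)$,
\[
\mathcal O_\nu=\sum_{c=qc_0}\frac{\bar\nu(c_0)}{|c|}\sum_{|h|_p\le R^{-1/2}}\mathcal G(h;c)\int e\Big(\frac{ht}c\Big)\widehat\Psi_{s,\nu}(h)\,d\varpi_{c/X}.
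\]
There are $\lle1$ values of $q$. We fix $q$ and $\theta$.

The terms with $h=0$ vanish unless $\theta\nu$ is principal, which happens for at most one $\nu$. Then $\mathcal G(0;c)/|c|=\sum_{k\mid c}\boldsymbol\mu(k)/k$, where $\boldsymbol\mu$ is the M\"obius function. Trivially, the integral and its derivative in $z=c/X$ are $\lle r^{-1/2}$. By partial summation and the P\'olya--Vinogradov inequality for $\nu$, these terms contribute $\lle1$.

\subsection{The dual moment}
For $h\neq0$ we expand $\Psi_{s,\nu}$ spectrally. This is justified because, by Lemma~\ref{l:norm}, it is rapidly decreasing along with its derivatives. Only generic $\sigma$ contribute. Write $\Psi^\sigma_{s,\nu}$ for the components and $\int d\sigma$ for the spectral measure, which is the counting measure on the cuspidal spectrum.

Let $\mathcal N_{\nu,\sigma}^2$ be the sum of the integrals $\int\|\mathcal D\Psi^\sigma_{s,\nu}\|^2ds$ over a fixed neighbourhood of the identity. Here $\mathcal D$ runs over the monomials of degree at most $10A$ in the derivatives in $s$ and in a basis of the real Lie algebra. Each $\mathcal D\Psi_s$ is a finite sum of functions of the form \eqref{e:product}, with Sobolev norms $\lle1$. The same is true after applying a fixed power of the Casimir operator. So Lemmas~\ref{l:norm} and \ref{l:saving} and Parseval's formula give
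\begin{equation}\label{e:parseval}
\sum_\nu\int Z_\sigma^{A+2}\,\mathcal N_{\nu,\sigma}^2\,d\sigma\lle r^{-1/2}.
\end{equation}

Let $W_\kappa(y;s)$ be attached to $\Psi_{s,\nu}^\sigma$ by Lemma~\ref{l:spectral}, and put
\[
H_\kappa(z,y)=\int e(yt/z)\,W_\kappa(y;s)\,d\varpi_z .
\]
Apply Lemma~\ref{l:spectral}(2) and Sobolev's inequality in $\log|y|$ and $s$, and integrate by parts in $t$. For $i+j\le2A$ we obtain
\begin{equation}\label{e:weight}
(z\partial_z)^i(y\partial_y)^jH_\kappa(z,y)\lle r^{1/4}p^{-\kappa/2}Z_\sigma\,\mathcal N_{\nu,\sigma}\,(1+|y/z|)^{-10}.
\end{equation}

Let $\eta$ be the primitive character inducing $\theta\nu$. Let $\mathfrak f$ be its conductor, and $\mathfrak f_p$ the $p$-part of $\mathfrak f$. By \cite[Lemma 3.1.3]{Miy}, up to a factor of modulus one that depends only on $\eta$ and the signs of $c$ and $h$,
\[
\frac{\mathcal G(h;c)}{|c|}=\mathfrak f^{-1/2}\sum_{\substack{|c|=\mathfrak fkn_1\\ |h|=n_1n_2}}\frac{\boldsymbol\mu(k)\eta(k)}k\,\bar\eta(n_2).
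\]
Write $n_i=p^{\kappa_i}m_i$ with $p\nmid m_i$. Fix the two signs, $k$ and $\kappa_2$. Then $\kappa_1$ is determined by $q$. As $k$ is squarefree, $\kappa=\kappa_1+\kappa_2$ satisfies
\begin{equation}\label{e:kappa}
\mathfrak f_p\,p^\kappa\ge qp^{\kappa_2-1}.
\end{equation}
The condition $N_0\mid c$ says that $m_1$ is a multiple of $N_0/(N_0,\mathfrak fk)$. The factor $\nu(m_1m_2)$ from Lemma~\ref{l:spectral}(2) cancels against the factor $\bar\nu(m_1)$ in $\bar\nu(c_0)$ and the factor $\bar\nu(m_2)$ in $\bar\eta(n_2)$. By \eqref{e:coefficient}, what remains is
\begin{equation}\label{e:dual}
\frac1{k\,\mathfrak f^{1/2}}\sum_{m_1,m_2}\frac{\lambda_\sigma(m_1m_2)\bar\theta(m_2)}{(m_1m_2)^{1/2}}\,H_\kappa\Big(\pm\frac{\mathfrak fkn_1}X,\pm\frac{n_1n_2}X\Big).
\end{equation}

Suppose first that $L(s,\sigma\otimes\bar\theta)$ is entire; $L(s,\sigma)$ always is, by Lemma~\ref{l:spectral}(1). Split $m_1$ and $m_2$ into smooth dyadic ranges. By \eqref{e:weight}, the ranges with $n_1n_2>X$ carry a rapidly decaying weight. Use the Hecke relation
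\[
\lambda_\sigma(m_1m_2)=\sum_{j\mid(m_1,m_2)}\boldsymbol\mu(j)\lambda_\sigma(m_1/j)\lambda_\sigma(m_2/j),
\]
apply Mellin inversion in both variables, and move both contours to the critical line. The sum over $j$ has weight $1/j$, and the local conditions at $pN_0$ change the Dirichlet series by factors $\lle1$. By \eqref{e:weight} and \eqref{e:kappa}, the expression \eqref{e:dual} is
\begin{equation}\label{e:dualbound}
\lle k^{-1}p^{-\kappa_2/2}\,q^{-1/2}r^{1/4}\,Z_\sigma\,\mathcal N_{\nu,\sigma}\,\mathcal I(\sigma,\theta).
\end{equation}

If $L(s,\sigma\otimes\bar\theta)$ has a pole, then $\sigma$ lies in one of $O(1)$ one-parameter families of Eisenstein series, and $\theta$ has conductor $r$. So $\mathfrak f_p\le r$, and $X/p^\kappa\lle r^2$ by \eqref{e:r} and \eqref{e:kappa}. Estimating \eqref{e:dual} trivially, we obtain \eqref{e:dualbound} with $r$ in place of $\mathcal I(\sigma,\theta)$. For these $\sigma$ we redefine $\mathcal I(\sigma,\theta)=r$.

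Now sum \eqref{e:dualbound} over $k\le X$, $\kappa_2\ge0$, $\nu$ and $\sigma$. Each $\sigma$ occurs for $O(1)$ characters $\nu$. Since $q\ge R^2$, the Cauchy--Schwarz inequality and \eqref{e:parseval} yield
\begin{equation}\label{e:final}
\sum_\nu|\mathcal O_\nu|\lle1+\frac1R\Big(\int Z_\sigma^{-A}\,\mathcal I(\sigma,\theta)^2\,d\sigma\Big)^{1/2},
\end{equation}
where $\sigma$ has conductor $r^2$, a divisor of $R^2$.

It remains to bound the Eisenstein part of the integral. The exceptional families contribute $O(r^2)$. The others come from primitive characters $\mu$ modulo $r$. We use the Weyl bound $L(\frac12+iu,\chi)\ll(C(\chi)(1+|u|))^{1/6+\eps}$ for Dirichlet $L$-functions \cite{PY2}. The $p$-parts of the conductors of $\mu^{\pm1}\bar\theta$ are at most $R^{3/2}$, so
\[
|L(\tfrac12+iu_2,\sigma\otimes\bar\theta)|^2\lle R\,(Z_\sigma+|u_2|)^{O(1)} .
\]
The classical bound $\sum_\mu|L(\frac12+iu,\mu)|^4\ll r^{1+\eps}(1+|u|)^{O(1)}$ takes care of $|L(\frac12+iu_1,\sigma)|^2$. Thus the Eisenstein part is $\lle rR\le R^2$.

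Proposition~\ref{p:key} now follows from Lemma~\ref{l:poincare}, \eqref{e:offsplit} and \eqref{e:final}. \qed

\subsection{The proof of Theorem~\ref{t:moment}}
Call $\delta>0$ \emph{attainable} if there is $A_0$ such that
\[
\mathcal M_{1\boxplus1}(\mathcal F)\ll_\eps R^{2+\delta+\eps}Z^{A_0}
\]
for all $\eps>0$ and all $(R,Z)$-families $\mathcal F$. Some $\delta$ is attainable, by the convexity bound and the estimate $|\mathcal F|\ll(RZ)^{O(1)}$.

Suppose that $\delta$ is attainable, and take $A$ large in terms of $A_0$. Apply this hypothesis to the families of Remark~\ref{r:twists}, for dyadic values of $Y$. For every $\theta$ as in that remark, including $\theta=1$, we get
\[
\sum_\sigma Z_\sigma^{-A}\,|L(\tfrac12+iu,\sigma\otimes\bar\theta)|^4\lle R^{2+\delta}(1+|u|)^{A_0}.
\]
By the Cauchy--Schwarz inequality, $\sum_\sigma Z_\sigma^{-A}\mathcal I(\sigma,\theta)^2\lle R^{2+\delta}$. Proposition~\ref{p:key} therefore gives
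\begin{equation}\label{e:halved}
\mathcal M_\rho(\mathcal F)\lle R^{2+\delta/2}
\end{equation}
for every $\rho$ and every $(R,Z)$-family $\mathcal F$. The power of $T$ implicit here does not depend on $\eps$. Taking $\rho=1\boxplus1$, we conclude that $\delta/2$ is attainable. Hence arbitrarily small $\delta$ are attainable, and \eqref{e:halved} proves Theorem~\ref{t:moment}. \qed

\end{document}
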